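# Almost every polygon can be heard, and isospectral sets of polygons are finite

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that almost every simple $n$-gon is determined among all polygons by its Dirichlet spectrum, and also by its Neumann spectrum. We also prove that every polygon, and every flat cone surface, is isospectral to only finitely many others. The proofs rest on a wave trace formula that holds to all orders and allows any number of geometric diffractions. The expansion at each singularity has a canonical sum. Its analytic continuation yields an invariant to which saddle connections contribute without cancellation.

## 1. Introduction

A *polygon* is a bounded connected open subset of $\mathbb R^2$ whose boundary is a finite disjoint union of simple closed polygonal curves. It is *simple* if its boundary is connected. A *flat cone surface* is a closed connected oriented surface with a flat metric having finitely many cone points. Translation surfaces and surfaces of convex polyhedra are examples.

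A *drum* is a polygon with Dirichlet conditions, a polygon with Neumann conditions, or a flat cone surface with the Friedrichs Laplacian. We only compare drums of the same kind.

**Theorem A.** *Let $n\ge3$. Outside a countable union of real-analytic hypersurfaces in the space of vertex positions, every simple $n$-gon $P$ has the following property. Any polygon with the same Dirichlet spectrum as $P$, or the same Neumann spectrum, is congruent to $P$.*

The competing polygon may have any number of sides, and it need not be generic, convex or simply connected. Explicit sufficient conditions on $P$ are given in §6.

**Theorem B.** *Every drum is isospectral to only finitely many drums, up to isometry. In particular, no polygon and no flat cone surface has a nontrivial isospectral deformation.*

### Previous results

Gordon, Webb and Wolpert [GWW] found isospectral noncongruent polygons, so exceptions must occur in Theorem A. The known positive results concern special families.

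- Triangles are determined among triangles [D, GM].
- Parallelograms are determined among parallelograms [LR].
- Non-obtuse trapezoids are determined among non-obtuse trapezoids [HLR].
- Regular and semi-regular polygons are determined among convex piecewise smooth domains with straight corners [EG].

To my knowledge, neither theorem was known even within the class of convex quadrilaterals. Theorems A and B are polygonal counterparts of the theorems of Wolpert [Wo] and McKean [McK] on hyperbolic surfaces. For smooth plane domains, isospectral sets are known to be compact [OPS]. For flat cone surfaces, compactness was announced as a goal in [FHH].

Wunsch [Wu] proved that the wave trace of a conic manifold is singular only at zero and at the lengths of closed diffractive geodesics; see also Hillairet [H1]. Wunsch asked for a full trace formula. The leading singularity is known for strictly diffractive orbits [FW]. On flat surfaces it is also known for orbits with one geometric diffraction [H2] and for isolated orbits with two [FHH]. Theorem C below gives the full expansion on flat cone surfaces for all orbits, apart from three constants attached to regular orbits, which we do not need to compute.

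The main obstacle to inverse results is that different orbits of the same length may cancel. Proposition 3 overcomes this without any genericity assumption.

Multiple Sommerfeld integrals of the kind used here appear in the physics literature [Š, HT]. Continuing a periodic orbit expansion analytically is an idea of Balian and Bloch [BB].

### Results used

Let $X$ be the drum itself if it is closed. If it is a polygon, let $X$ be its double, with reflection $\iota$. We take $\Delta\ge0$ and write $U(t)=e^{-it\sqrt\Delta}$.

**(H) Heat invariants** [vdBS, C, M]. The spectrum determines the area, the perimeter, and the sum $\sum(2\pi/A-A/2\pi)$ over the cone angles $A$ of $X$.

**(P) Propagation** [CT, MW, Wu, H1]. Singularities of $U(t)f$ travel at unit speed along diffractive geodesics, which may leave a cone point in any direction.

We also use the standard consequence of (P) from [H2, FW]. Microlocally between two covectors away from the cone points, $U(t)$ is a finite sum over the diffractive geodesics joining them. Each summand is a product of short-time propagators of the plane or of one cone, separated by microlocal cutoffs to points of that geodesic.

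## 2. The trace formula

### 2.1. A finite cover

A cone point is *diffractive* unless its angle is $2\pi/q$ with $q\in\mathbb N$. Let $\Sigma_X$ be the set of diffractive points. We regard the other cone points as orbifold points and remove them by passing to a finite normal cover $Y\to X$.

If $\Sigma_X=\emptyset$, then $X$ is a flat orbifold. Let $Y$ be the torus defined by the translations in its orbifold group.

Otherwise the orbifold fundamental group of $X\setminus\Sigma_X$ is a free product of copies of $\mathbb Z$ and of the groups $\mathbb Z/q_i$. Map it to its abelianization tensored with $\mathbb Z/\operatorname{lcm}(q_i)$. The kernel is characteristic and torsion-free. Let $Y$ be the completion of the corresponding cover. Its degree is bounded in terms of the genus of $X$, the number of cone points and the $q_i$.

The cone set $\Sigma$ of $Y$ is the preimage of $\Sigma_X$. Let $G^+$ be the deck group. Let $G=G^+$ for a closed drum, and let $G$ consist of all lifts of $1$ and $\iota$ for a polygon. Write $o=o(g)=\pm1$ according as $g$ preserves or reverses orientation. Put $\tau(g)=o(g)$ for Dirichlet conditions and $\tau(g)=1$ otherwise. The wave trace of the drum is then
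$$w(t)=\frac1{|G|}\sum_{g\in G}\tau(g)\operatorname{Tr}\big(g^*U_Y(t)\big).$$

The angles at $\Sigma_X$ do not divide $2\pi$. Hence:

**(F)** No element of $G^+$, including the identity, fixes a point of $\Sigma$ and rotates the directions there by $\pm2\pi$.

### 2.2. Chains and their integrals

A *saddle connection* is an oriented geodesic segment in $Y$ that meets $\Sigma$ exactly at its endpoints. Its length is a *saddle length*, and $\bar\sigma$ denotes the reverse of $\sigma$. There are finitely many saddle connections below any given length.

A *$g$-chain* is a sequence $\gamma=(\sigma_1,\dots,\sigma_N)$ of saddle connections such that $\sigma_j$ ends where $\sigma_{j+1}$ begins, with $\sigma_{N+1}=g\sigma_1$. A *chain* is a $g$-chain for some $g\in G$. Put $r_j=|\sigma_j|$. The length of $\gamma$ is $\sum r_j$.

Let $A_j$ be the cone angle at the end of $\sigma_j$. Let $\theta_j\in\mathbb R/A_j\mathbb Z$ be the counterclockwise angle from $\bar\sigma_j$ to $\sigma_{j+1}$. Call $j$ *geometric* if $\theta_j\equiv\varepsilon_j\pi$ for a sign $\varepsilon_j$. This sign is unique by (F).

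Define
$$d_A(\theta)=\frac1{2A}\Big(\cot\frac{\pi(\theta-\pi)}A-\cot\frac{\pi(\theta+\pi)}A\Big),\qquad d_j(\xi)=d_{A_j}(\theta_j+\xi).$$
The function $d_A$ is even. It has simple poles at $\theta\equiv\pm\pi$ with residues $\pm1/2\pi$. With $\mu=2\pi/A$,
$$d_A(\theta)=-\frac2A\sum_{l\ge1}\sin(l\pi\mu)\,e^{il\mu\theta}\qquad(\operatorname{Im}\theta>0).\tag{1}$$

Call $b\in\mathbb R^N$ *admissible* if $\varepsilon_j(b_{j+1}-b_j)>0$ for every geometric $j$, where $b_{N+1}=ob_1$. Such a $b$ exists unless $o=1$ and all $j$ are geometric with the same sign. In that case $\gamma$ bounds a cylinder, and we call it *pinched*.

For an unpinched chain and a small admissible $b$, set
$$I_\gamma(\kappa)=\int_{\mathbb R^N+ib}\ \prod_{j=1}^N e^{-\kappa r_j\cosh u_j}\,d_j\big(-i(u_{j+1}-u_j)\big)\,du,\qquad u_{N+1}=ou_1,\quad\kappa>0.\tag{2}$$
By Cauchy's theorem this does not depend on $b$.

For a pinched chain, let $I_\gamma$ be the sum over $l=2,\dots,N$ of the integrals (2) in $l$ variables formed with

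- the lengths $r_1+r_{l+1}+\dots+r_N,\ r_2,\dots,r_l$;
- the functions $d_1,\dots,d_l$;
- the signs $\varepsilon_1,\dots,\varepsilon_{l-1},-\varepsilon_l$ in the definition of admissibility.

We also need the oscillatory version of (2). Let $\chi$ be an even cutoff with small support, equal to $1$ near $0$. Put $S_j(\xi)=i\,d_j(\xi+i\varepsilon_j0)$, omitting the $i0$ if $j$ is not geometric. Set
$$Z_\gamma(k)=\int_{\mathbb R^N}\prod_{j=1}^N\chi(\varphi_j)\,e^{ikr_j\cos\varphi_j}\,S_j(\varphi_{j+1}-\varphi_j)\,d\varphi,\qquad\varphi_{N+1}=o\varphi_1.$$
The product is a boundary value from the direction $ib$. For pinched chains we take the same sum as before.

**Lemma 1.** *If $\gamma$ has length $L$, then*
$$e^{\kappa L}I_\gamma(\kappa)=c+\int_0^\infty h(\rho)e^{-\kappa\rho^2}d\rho,$$
*where $h$ is real-analytic on $[0,\infty)$ and has polynomial growth. The asymptotic expansion of $e^{-ikL}Z_\gamma(k)$ is obtained from that of $e^{\kappa L}I_\gamma(\kappa)$ by setting $\kappa=e^{-i\pi/2}k$.*

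*Proof.* Let $b\to0$ and put $p_j=\sqrt{2r_j}\sinh(u_j/2)$. Then $\sum r_j\cosh u_j=L+|p|^2$, and
$$e^{\kappa L}I_\gamma=\langle H,\,a(p)e^{-\kappa|p|^2}\rangle,\qquad H=\prod_{j\text{ geometric}}\Big(\frac{p_{j+1}}{\sqrt{r_{j+1}}}-\frac{p_j}{\sqrt{r_j}}+i\varepsilon_j0\Big)^{-1}.$$
Here $r_{N+1}=r_1$, and $a$ is real-analytic on $\mathbb R^N$ with derivatives of polynomial growth. The distribution $H$ is homogeneous of degree $-N'$, where $N'\le N$ is the number of geometric indices. Polar coordinates give
$$h(\rho)=\rho^{N-1-N'}\langle H|_{S^{N-1}},a(\rho\,\cdot)\rangle.$$
If $N'=N$, then $H$ has mean zero on the sphere, and it is a principal value plus a multiple of $\delta$ [Hö, §3.2]. This produces $c$ and shows that $h$ is analytic at $0$.

For $Z_\gamma$ use $p_j=\sqrt{2r_j}\sin(\varphi_j/2)$. This gives the same representation with $e^{-ik\rho^2}$ and a cutoff. The substitution $\varphi=-iu$ turns one amplitude into the other. So it multiplies the coefficient of $\rho^{l-1}d\rho$ by $(-i)^l$. Finally, $(-i)^l\kappa^{-l/2}=(ik)^{-l/2}$ when $\kappa=e^{-i\pi/2}k$. ∎

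**Theorem C.** *For each $L>0$ there are constants $c_1,c_2,c_3$ with the following property. Put*
$$I_L(\kappa)=\frac1{|G|}\sum_{g\in G}\tau(g)\sum_{\substack{g\text{-chains }\gamma\\ \text{of length }L}}\frac{I_\gamma(\kappa)}{N(\gamma)}+c_1\kappa K_1(\kappa L)+c_2K_0(\kappa L)+c_3e^{-\kappa L}.\tag{3}$$
*Then near $t=L$, modulo smooth functions,*
$$w(t)\equiv\frac1{2\pi i}\int_1^\infty e^{-ikt}Z_L'(k)\,dk,$$
*where $e^{-ikL}Z_L(k)$ is a symbol whose full expansion is that of $e^{\kappa L}I_L(\kappa)$ at $\kappa=e^{-i\pi/2}k$.*

*The function $I_L$ itself is determined by the spectrum. It vanishes identically if and only if $w$ is smooth near $L$. If $\Sigma\neq\emptyset$ and $I_L\ne0$, then $L$ or $2L$ is the length of a chain.*

Here $K_0,K_1$ are the modified Bessel functions. As a check, take two geometric diffractions of opposite signs. Theorem C gives the leading singularity $\frac{\sqrt{r_1r_2}}{4\pi^2i}(t-L-i0)^{-1}$, which is formula (0.1) of [FHH].

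## 3. Proof of Theorem C

Write $\omega(\varphi)=(\cos\varphi,\sin\varphi)$ and $e_1=\omega(0)$. Let $U_0$ be the propagator of the plane. *Negligible* means $O(k^{-\infty})$.

### Step 1. One diffraction

On the cone of angle $A$, with polar coordinates $(\rho,\theta)$, let $\nu=\sqrt{-\partial_\theta^2}$. Summing the Fourier series shows that $e^{-i\pi\nu}$ is convolution with $S(\theta)=i\,d_A(\theta)$. The prescription is $+i0$ at $\theta\equiv\pi$ and $-i0$ at $\theta\equiv-\pi$.

Consider the geodesic that enters along $\theta=0$ and leaves along $\theta=\theta_0$. Use oriented Euclidean charts in which its two halves are the negative and the positive $x_1$-axis. Define $\mathcal S$ by
$$\widehat{\mathcal Sf}(k\omega(\varphi))=\chi(\varphi)\int S(\theta_0+\varphi-\varphi')\chi(\varphi')\hat f(k\omega(\varphi'))\,d\varphi'.$$
We claim that $U(t)=\mathcal SU_0(t)$ microlocally between a covector on the incoming half and a covector on the outgoing half.

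Let $f$ be compactly supported and microlocalized near the incoming covector. Put $a(k,\varphi)=(2\pi)^{-2}k\chi(\varphi)\hat f(k\omega(\varphi))$ and
$$F(t,\rho,\theta)=\int_1^\infty e^{-ikt}\int_{\mathcal C}e^{ik\rho\cos\zeta}\big(e^{i(\zeta-\pi)\nu}a\big)(k,\theta)\,d\zeta\,dk.$$
The contour $\mathcal C$ runs from $-\pi/2+i\infty$ to $-\pi/2$, then to $3\pi/2$, then to $3\pi/2+i\infty$. By the Schläfli–Sommerfeld formula the inner integral is $2\pi e^{-i\pi\nu/2}J_\nu(k\rho)a$. Hence $F(t)=U(t)F(0)$.

A real $\zeta$ contributes the radial frequency $k\cos\zeta$, and the vertical rays contribute radial frequency zero. So only $\zeta$ near $\pi$ matters near incoming radial covectors, and only $\zeta$ near $0$ matters near outgoing ones.

Localize in $\zeta$ with even cutoffs, and use $\cos(\zeta\nu)a(\theta)=\frac12(a(\theta+\zeta)+a(\theta-\zeta))$. The two parts of the inner integral become
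$$\int\chi(\zeta)e^{-ik\rho\cos\zeta}a(k,\theta+\zeta)\,d\zeta\qquad\text{and}\qquad\int\chi(\zeta)e^{ik\rho\cos\zeta}(e^{-i\pi\nu}a)(k,\theta+\zeta)\,d\zeta.$$
Microlocally these give $U_0(t)f$ and $\mathcal SU_0(t)f$.

Thus $F(0)-f$ is smooth near all incoming radial covectors at the relevant radius. By (P), $U(t)f-\mathcal SU_0(t)f$ is smooth near the outgoing covector. The neighbourhoods do not depend on $f$, so the closed graph theorem gives the claim.

### Step 2. Several diffractions

Develop a diffractive geodesic along the $x_1$-axis. By (P) and Step 1, its contribution to $U(t)$ is a product of translates of operators $\mathcal S$, free propagators and microlocal cutoffs.

The intermediate cutoffs can be dropped. Indeed, under the Radon transform $\mathcal S$ becomes the identity tensored with a pseudodifferential operator in $\varphi$, and all supports stay compact. So $\mathcal S$ can move a singularity only if its ray passes through the vertex, and then it rotates the ray about the vertex. A ray rotated off the axis misses all later vertices and never regains the direction $e_1$.

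Fix $g$ and a $g$-chain $\gamma$ of length $L$. Use oriented coordinates along $\sigma_1=[0,r_1]\times\{0\}$. The contribution of $\gamma$ to the kernel $U(t,gx,y)$ near $\sigma_1$ is therefore
$$\frac1{4\pi^2}\int_1^\infty e^{-ikt}\int E(x)E'(y)\,\Phi\;d\varphi_1\cdots d\varphi_{N+1}\;k\,dk.\tag{4}$$
Here $\varphi=o\varphi_{N+1}$, $\varphi'=\varphi_1$, and
$$E(x)=e^{ikx\cdot\omega(\varphi)},\quad E'(y)=e^{-iky\cdot\omega(\varphi')},\quad\Phi=\chi(\varphi_{N+1})\prod_{j=1}^N\chi(\varphi_j)e^{ikr_j\cos\varphi_j}S_j(\varphi_{j+1}-\varphi_j).$$

### Step 3. Moving the trace away from the cone points

We use a Rellich identity. Let $V$ be a smooth vector field on $Y\setminus\Sigma$ that equals $\rho\partial_\rho$ near each cone point. Then $B=2\Delta-[\Delta,V]$ vanishes near $\Sigma$.

By their Bessel expansions, $V$ maps eigenfunctions into the domain of $\Delta$. So $[\Delta,V]$ has zero matrix elements within each eigenspace, and
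$$2\operatorname{Tr}\big(\Delta g^*U(t)\big)=\operatorname{Tr}\big(Bg^*U(t)\big).\tag{5}$$
For any vector field $W$ we also have
$$E'\,[\Delta,W\cdot\nabla]E=\operatorname{div}\mathbf j_W,\qquad\mathbf j_W=(W\cdot\nabla E)\nabla E'-E'\nabla(W\cdot\nabla E).\tag{6}$$

By (P), the singularity of (5) at $L$ comes only from *closed rays*. These are diffractive geodesics of length $L$ from a unit covector $z$ over $Y\setminus\Sigma$ to $gz$. A closed ray that meets $\Sigma$ is the same thing as a $g$-chain together with an interior point of $\sigma_1$. Call the other closed rays *regular*.

If $o=1$, the regular closed rays fill finitely many cylinders bounded by chains, or tori if $\Sigma=\emptyset$. If $o=-1$, they form finitely many isolated closed geodesics, each lying in a family of regular closed rays for $g^2$ of length $2L$.

Take a microlocal partition of unity that equals $\beta(x_2)$ near each first segment $\sigma_1$ and near each isolated closed geodesic. Here $\beta=1$ near $0$ and has small support. These pieces are disjoint in phase space over $\operatorname{supp}B$. The remaining weight meets only the regular families.

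Write each contribution to (5) as $(2\pi)^{-2}\int e^{-ikt}\mathcal T(k)\,k\,dk$. It then contributes
$$\int e^{-ikt}\,\frac{\mathcal T(k)}{8\pi^2k}\,dk\tag{7}$$
to $\operatorname{Tr}(g^*U(t))$.

### Step 4. Regular closed rays

Call $\mathcal T$ *elementary* if, up to negligible terms,
$$\mathcal T=\int\chi(\varphi)\,p(k\omega(\varphi))\,e^{ikL\cos\varphi}d\varphi$$
for a polynomial $p$ of degree at most $2$ with $p(0)=0$.

In that case, parity and one integration by parts show that $\mathcal T/k$ is a linear combination of the $k$-derivatives of $\int\chi e^{ikL\cos\varphi}d\varphi$ and $k\int\chi\cos\varphi\,e^{ikL\cos\varphi}d\varphi$. As in Lemma 1, these correspond to multiples of $K_0(\kappa L)$ and $\kappa K_1(\kappa L)$.

On a regular family the kernel is a translate of the free kernel. The operator $B$ has order two and no constant term. So these contributions are elementary, whatever the weight.

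On an isolated closed geodesic, $EE'=e^{-2ikx_2\sin\varphi'}$ and $E'BE=2k^2EE'-\operatorname{div}\mathbf j_V$. After integration, the divergence leaves only a term supported where $\beta'\ne0$. There the phase is nonstationary, so this term is negligible. The term $2k^2EE'$ gives $\mathcal T=\mathrm{const}\cdot ke^{ikL}$, which accounts for $c_3e^{-\kappa L}$.

### Step 5. Unpinched chains

A chain contributes
$$\mathcal T_\gamma=\iint\beta(x_2)\,(E'BE)(x)\,\Phi\;d\varphi_1\cdots d\varphi_{N+1}\,dx.$$

With $\beta$ fixed, we may shrink the support of $\chi$ at will, whether or not $\gamma$ is pinched. To see this, integrate by parts with $\sum_j\tan\varphi_j\,\partial_{\varphi_j}-x_2\partial_{x_2}$. This vector field maps each factor $(\varphi_{j+1}-\varphi_j\pm i0)^{-1}$ to a smooth multiple of itself, and it annihilates $x_2(\sin\varphi-\sin\varphi')$. It maps the rest of the phase to a combination of all the $\sin\varphi_j\tan\varphi_j$ with strictly negative coefficients.

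Write $V=(x-W)\cdot\nabla$ along $\sigma_1$. Then $B=[\Delta,W\cdot\nabla]$, with $W=0$ near the start of $\sigma_1$ and $W=r_1e_1$ near its end. By (6) and the divergence theorem, $\mathcal T_\gamma$ is a term containing $\beta'$ plus the flux
$$k^2r_1\iint\beta(x_2)\cos\varphi\,(\cos\varphi+\cos\varphi')\,EE'\,\Phi\;d\varphi_1\cdots d\varphi_{N+1}\,dx_2\tag{8}$$
through a line $x_1=\mathrm{const}$ near the end of $\sigma_1$.

Suppose $\gamma$ is unpinched, and let $x_2$ be bounded away from $0$. Take an admissible $b$, and perturb $b_{N+1}$ so that $ob_{N+1}-b_1$ has the sign of $x_2$. The product $\prod S_j$ is a boundary value from the direction $ib$, so its wavefront set lies in $\{\xi\cdot b\ge0\}$ [Hö, Thm. 8.1.6]. When $\operatorname{supp}\chi$ is small, the derivative of the phase along $b$ is at least $ck|x_2|$. Hence the $\varphi$-integral is $O((k|x_2|)^{-\infty})$.

It follows that the $\beta'$ term is negligible and that $\beta$ can be replaced by $1$ in (8). The $x_2$-integral then gives $2\pi\delta(\varphi-\varphi')/(k\cos\varphi)$. Thus
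$$\frac{\mathcal T_\gamma}{8\pi^2k}=\frac1{2\pi}\int r_1\cos\varphi_1\;\Phi\big|_{\varphi_{N+1}=o\varphi_1}\,d\varphi_1\cdots d\varphi_N+O(k^{-\infty}).$$

The shift $(\sigma_1,\dots,\sigma_N)\mapsto(\sigma_2,\dots,\sigma_N,g\sigma_1)$ permutes the $g$-chains and relabels the variables. When $o=-1$, this uses the evenness of $S$. So in the sum over chains we may replace $r_1\cos\varphi_1$ by $N^{-1}\sum r_j\cos\varphi_j$. The total amplitude in (7) is $\sum_\gamma Z_\gamma'(k)/(2\pi iN)$, as required.

### Step 6. Pinched chains

Let $\tilde S_l$ be $S_l$ with the opposite $i0$ prescription. The residue of $d_l$ at $0$ is $\varepsilon_l/2\pi$, so $S_l=\tilde S_l+\delta$. Hence
$$S_1\cdots S_N=\sum_{l=2}^NS_1\cdots S_{l-1}\tilde S_l\,\delta\cdots\delta\;+\;S_1\,\delta\cdots\delta.\tag{9}$$
We use the average of the $N$ cyclic shifts of this identity. Step 5 applies to each term of the sum over $l$. After summing over chains, these terms again give $\sum_\gamma Z_\gamma'/(2\pi iN)$.

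It remains to show that the last term of (9) is elementary. It has the single singular factor $S_1(\varphi-\varphi')$. For $x_2$ bounded away from $0$, the argument of Step 5 shows that $S_1$ is negligible on one side of the axis and $\tilde S_1$ is negligible on the other. On that other side only $\delta(\varphi-\varphi')$ survives. So every term containing $\beta'$ is elementary.

For constant $W$ we have $\operatorname{div}\mathbf j_W=0$. We may therefore move the line in (8), at the cost of another term containing $\beta'$. Move it so that the phase is $k(L\cos\varphi+x_2\eta)$, where $\eta=\sin\varphi-\sin\varphi'$.

In the variables $(\varphi,\eta)$, the amplitude near the origin is
$$\frac{\cos\varphi(\cos\varphi+\cos\varphi')}{\cos\varphi'}S_1(\varphi-\varphi')=\frac{c\cos^2\varphi}{\eta+i\varepsilon_10}+\Lambda(\varphi,\eta),$$
with $\Lambda$ smooth. The regular part of $S_1$ contributes a multiple of $\cos\varphi$ to $\Lambda(\varphi,0)$. The polar part is odd under $(\varphi,\eta)\mapsto(-\varphi,-\eta)$, so it contributes an odd function of $\varphi$.

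Integrating in $\eta$ and $x_2$ leaves multiples of $k^2\int\chi\cos^2\varphi\,e^{ikL\cos\varphi}d\varphi$ and $k\int\chi\cos\varphi\,e^{ikL\cos\varphi}d\varphi$. Both are elementary. This proves the formula for $w$.

### Step 7. The spectrum determines $I_L$

The singularity of $w$ at $L$ determines the asymptotic series of $e^{\kappa L}I_L(\kappa)$. Its $\kappa^{1/2}$ term determines $c_1$. The rest of (3) has the form given in Lemma 1. So the series determines $c$ and the Taylor series of $h$ at $0$, and hence it determines the analytic function $h$. In particular, $w$ is smooth near $L$ exactly when $I_L=0$.

The last assertion of the theorem follows from the description of closed rays in Step 3. ∎

## 4. An invariant without cancellation

The terms of (3) continue analytically in $\kappa$ to $\arg\kappa=-3\pi/2$, as shown below. When the limit exists, define
$$m(I)=\lim_{y\downarrow0}\;y^2\int_0^\infty e^{-ky}\,I(e^{-3\pi i/2}k)\,dk.$$
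The last three terms of (3) are $O(k^{1/2})$ at infinity on this ray, so they have $m=0$.

Call a chain *dominated* if one segment is longer than all the others together. Every one-segment chain is dominated. Put
$$e_\pm(\theta)=\mathbf 1[\theta\equiv0]-\mathbf 1[\theta\equiv\pm2\pi],$$
with congruences taken modulo the cone angle.

**Lemma 2.**

1. *If $o=-1$, or if $\gamma$ is dominated, then $m(I_\gamma)=0$.*
2. *If $o=1$, $N=2$ and $r_1=r_2=r$, then*
$$m(I_\gamma)=\frac r\pi\big(e_-(\theta_1)e_+(\theta_2)+e_+(\theta_1)e_-(\theta_2)\big).$$

*Proof.* Merging segments preserves domination. So it suffices to treat the integrals (2), with any signs for which an admissible $b$ exists. Below, $c$ and $C$ are positive constants independent of $y$.

*Continuation.* Let $\psi=5\pi/4$ and let $\eta>0$ be small. For $s\in\mathbb R$ put
$$v(s)=\max(-\psi,\min(s,\psi)),\qquad x(s)=s-v(s)+\eta v(s).$$
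Both functions are odd, and $x$ is strictly increasing. Write $x_j=x(s_j)$, $v_j=v(s_j)$ and $s_{N+1}=os_1$. Deform the contour through
$$u_j=x_j+i(b_j+\lambda v_j),\qquad0\le\lambda\le1.$$
The argument of $d_j$ is real only when $s_{j+1}=s_j$. It then equals $b_{j+1}-b_j$, which is not a pole. So no pole is crossed.

The integral converges when $|\arg\kappa+\lambda\psi|<\pi/2-\max|b_j|$. This continues $I_\gamma$ to $\arg\kappa=-3\pi/2$. From now on $\lambda=1$.

*Estimates.* Put $T=\sum r_j\cosh u_j$. Since $\operatorname{Im}\cosh u_j=\sinh x_j\sin(b_j+v_j)$, we have
$$\operatorname{Im}T\le C_0\eta-c\sum\sinh|x_j|.$$
Choose $\eta=y/(2C_0)$. Then $\operatorname{Re}(y+iT)\ge y/2+c\sum\sinh|x_j|$, and
$$\mathcal K(y):=\int_0^\infty e^{-ky}I_\gamma(e^{-3\pi i/2}k)\,dk=\int\frac{\prod_jd_j}{y+iT}\,du.$$
For bounded $s$ we have $\operatorname{Re}T=\sum r_j\cos(b_j+s_j)+O(\sum|x_j|)$. For large $s$ the $\sinh$ terms dominate. Hence
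$$|y+iT|\ge c\,e^{c|s|}\Big(y+\Big|\sum r_j\cos(b_j+s_j)\Big|\Big).\tag{10}$$

Let $Ds=s_{j+1}-s_j$, and define $Dv$ and $Dx$ likewise. The poles of $d_j$ occur where $Dv-iDx=p$, for $p$ in a discrete set of nonzero real numbers. We have $|Dx|\ge\eta|Dv|$ and $|Dx|\ge|Ds-Dv|$. Therefore $|Dv-iDx-p|\ge c(y+|Ds-p|)$. Since $Dv$ is bounded, only finitely many $p$ matter, and
$$|d_j|\le C\Big(1+\sum_p\frac1{y+|s_{j+1}-s_j-p|}\Big).\tag{11}$$

*Part 1.* If $o=-1$, the $N$ differences $s_{j+1}-s_j$ are coordinates on $\mathbb R^N$. Then (10) and (11) give $\mathcal K(y)=O(y^{-1}|\log y|^N)$.

Suppose $o=1$ and $\gamma$ is dominated. Use $s_1$ and the first $N-1$ differences as coordinates, and bound $|d_N|$ by $C/y$. With the differences fixed,
$$\sum r_j\cos(b_j+s_j)=R\cos(s_1+\mathrm{const}),\qquad R=\Big|\sum r_je^{i(b_j+s_j)}\Big|.$$
Domination gives $R\ge c$. So the $s_1$-integral of $|y+iT|^{-1}$ is $O(|\log y|)$, and again $\mathcal K(y)=O(y^{-1}|\log y|^N)$.

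*Part 2.* Let $\xi=(b_2+s_2)-(b_1+s_1)$, and let $\varphi$ be the mean of $b_1+s_1$ and $b_2+s_2$. The sum in (10) is $2r\cos(\xi/2)\cos\varphi$. If $|\xi|\ge11\pi/4$, then some $|x_j|\ge c$, so $|y+iT|\ge ce^{c|s|}$. Thus the region away from $\xi=\pm\pi$ contributes $O(y^{-1}|\log y|^2)$, as in Part 1.

Near $\xi=\pi$, substitute $\xi=\pi+y\zeta_1$. By (10) and (11), the integrand of $y^2\mathcal K(y)$ is bounded by $Ce^{-c|\varphi|}(1+|\zeta_1|)^{-2}$. So dominated convergence applies.

The integrand tends to $0$ if some $|s_j|>\psi$ in the limit. What remains is a $\varphi$-interval close to $(-3\pi/4,3\pi/4)$. On it,
$$u_2-u_1=i(\pi+y\zeta),\qquad\zeta\to\zeta_1-ic',\qquad T/y\to-r\zeta\cos\varphi,$$
where $c'>0$ is constant.

Put
$$R_1=\operatorname{Res}_{\pi}d_1=\frac{e_-(\theta_1)}{2\pi},\qquad R_2=\operatorname{Res}_{-\pi}d_2=-\frac{e_+(\theta_2)}{2\pi}.$$
Then $y^2d_1d_2\to-R_1R_2/\zeta^2$, while $du_1du_2\sim-d\xi\,d\varphi$. The limit is therefore
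$$R_1R_2\int d\varphi\int_{\operatorname{Im}\zeta=-c'}\frac{d\zeta}{\zeta^2(1-ir\zeta\cos\varphi)}.$$
On the inner contour, $\operatorname{Re}(1-ir\zeta\cos\varphi)\ge1/2$. If $\cos\varphi<0$, both poles lie above the contour and the inner integral vanishes. If $\cos\varphi>0$, only $\zeta=0$ lies above it, and the inner integral is $-2\pi r\cos\varphi$.

The total is $-4\pi rR_1R_2=\frac r\pi e_-(\theta_1)e_+(\theta_2)$. The symmetry $(u,\theta,b)\mapsto-(u,\theta,b)$ gives the other term, from $\xi=-\pi$. ∎

Let $n(r)$ be the number of saddle connections of length $r$ in $Y$.

**Proposition 3.** *Suppose that every chain of length $2r$ is dominated or consists of two segments of length $r$. Then $m(I_{2r})$ exists, it vanishes if $n(r)=0$, and*
$$m(I_{2r})\ge\frac{r\,n(r)}{\pi|G|}.$$

*Proof.* By Lemma 2, only chains with $g\in G^+$ and two segments of length $r$ contribute. For these, $\tau(g)=1$.

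Expand the formula in Lemma 2(2). A negative term requires one of $\theta_1,\theta_2$ to be $0$ and the other to be $\pm2\pi$. If $\theta_1\equiv0$, then $\sigma_2=\bar\sigma_1$. If $\theta_2\equiv0$, then $\sigma_2=g\bar\sigma_1$. In either case the other condition says that $g$ fixes an endpoint of $\sigma_1$ and rotates by $\pm2\pi$ there. This contradicts (F), so there are no negative terms.

Each of the $n(r)$ chains $(\sigma,\bar\sigma)$ with $g=1$ contributes $\frac1{|G|}\cdot\frac12\cdot\frac{2r}\pi$. ∎

Let $\mathcal A=\operatorname{sing\,supp}w\cap(0,\infty)$. This set has no accumulation point in $[0,\infty)$.

**Corollary 4.**

1. *The spectrum determines whether $\Sigma$ is empty. If it is not, the spectrum determines the shortest saddle length $r_0$.*
2. *For every saddle length $r$, either $2r\in\mathcal A$, or $2r$ is a sum of saddle lengths that are all smaller than $r$.*

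*Proof.* Proposition 3 applies to every $r\le r_0$, and to every $r$ if $\Sigma=\emptyset$. It gives $m(I_{2r})=0$ for $r<r_0$ and $m(I_{2r_0})>0$. This proves (1).

For (2), suppose $2r$ is not such a sum. Then every chain of length $2r$ has a segment of length at least $r$. If that length exceeds $r$, the chain is dominated. If it equals $r$, the other segments sum to $r$. There must then be only one of them, since otherwise doubling them would write $2r$ as a sum of smaller lengths. So Proposition 3 applies, and $I_{2r}\ne0$. ∎

## 5. Proof of Theorem B

Fix a spectrum. *Bounded* will mean bounded over all drums with this spectrum.

Suppose first that $\Sigma=\emptyset$. A polygon with all angles of the form $\pi/q$ is a rectangle or is similar to one of three triangles, so (H) suffices. A closed drum is the quotient of a torus by a rotation group of order $q\in\{1,2,3,4,6\}$. The positive eigenvalues of the torus are those of the drum, with multiplicities multiplied by $q$. A flat $2$-torus is determined by its spectrum, so this case is finished.

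Now assume $\Sigma\neq\emptyset$. By Corollary 4, the number $r_0$ is fixed.

**The topology is bounded.** The open discs of radius $r_0/2$ about the points of $\Sigma$ are embedded and disjoint in $Y$. Dividing by the degree of the cover gives
$$\sum_{v\in\Sigma_X}A_v\le8\operatorname{Area}(X)/r_0^2.$$
The Gauss–Bonnet formula reads
$$\sum_{v\in\Sigma_X}(2\pi-A_v)+2\pi\sum_i(1-1/q_i)=2\pi(2-2\operatorname{genus}X).$$
It therefore bounds the genus and the number of cone points. The third heat invariant then bounds the $q_i$. So the degree of $Y\to X$ is bounded. Hence so are the area of $Y$, the number of its cone points, and its total cone angle.

**There is a bounded triangulation.** The surface $Y$ has a Delaunay triangulation with vertex set $\Sigma$ [MS, BS]. Its edges are saddle connections, and each triangle is inscribed in an immersed disc with no cone point in its interior. The number of triangles is the total cone angle divided by $\pi$. The edges have length at most $2\max_Y\operatorname{dist}(\cdot,\Sigma)$.

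This maximum is attained on the Voronoi graph. The graph is connected, because its complement consists of discs. It contains the midpoint of a shortest saddle connection.

Each Voronoi edge is the base of two triangles with apex in $\Sigma$. Their height is half the length of the dual saddle connection, so it is at least $r_0/2$. These triangles tile $Y$. Hence the graph has total length at most $2\operatorname{Area}(Y)/r_0$. All Delaunay edges therefore have length at most $r_0+4\operatorname{Area}(Y)/r_0$, which is at most some fixed $R$.

**The number of saddle connections of length at most $R$ is bounded.** Cover the directions at $\Sigma$ by boundedly many open intervals of angle less than $r_0/(2R+2r_0)$. Suppose that a subinterval of one of them contains no saddle connection shorter than $\rho$, where $\rho\le R$. We claim that it contains at most one shorter than $\rho+r_0/2$.

Otherwise, two adjacent ones span an immersed triangle with no other cone point. Its third side is a saddle connection shorter than $r_0$, which is impossible.

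Removing the one exceptional direction leaves at most two subintervals. Iterating, each original interval contains at most $2^{2+2R/r_0}$ saddle connections of length at most $R$. Let $D$ be the resulting bound on their total number.

**Conclusion.** Let $\langle\mathcal A\rangle$ be the set of finite sums of elements of $\mathcal A$. It is locally finite and depends only on the spectrum. By Corollary 4(2) and induction, the $j$-th smallest saddle length lies in $2^{-j}\langle\mathcal A\rangle$. So all Delaunay edge lengths lie in the fixed finite set
$$2^{-D}\langle\mathcal A\rangle\cap(0,R].$$

Thus $Y$ is glued from boundedly many triangles taken from a finite list, and only finitely many $Y$ occur. Each has a finite isometry group, since an isometry is determined by its orientation character and the image of one shortest saddle connection. So only finitely many quotients $Y/G$ occur. The drum is $Y/G$, and isometric plane domains are congruent. ∎

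## 6. Proof of Theorem A

Let $P$ be a simple $n$-gon with angles $\alpha_1,\dots,\alpha_n$. A *generalized diagonal* is a side, or a billiard path from a vertex to a vertex that meets no vertex in between. Consider the following conditions.

**(G1)** If $e$ is a side and $|e|=\sum c_i|\sigma_i|$, with positive rational $c_i$ and generalized diagonals $\sigma_i$, then every $\sigma_i$ is $e$.

**(G2)** For $i\ne j$, the numbers $1,\ \pi/\alpha_i,\ \pi/\alpha_j$ are linearly independent over $\mathbb Q$.

**Lemma 5.** *Both conditions hold outside a countable union of real-analytic hypersurfaces.*

*Proof.* For (G2), note that $P\mapsto(\alpha_i,\alpha_j)$ is a submersion.

For (G1), place $e$ horizontally. Discard the polygons that have a vertical side, or in which another pair of vertices lies on a horizontal line. The combinatorial type of a generalized diagonal consists of its endpoints and the sequence of sides it hits. Each type occurs on an open set of polygons, on which its length is analytic.

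Stretch $P$ by $(x_1,x_2)\mapsto(x_1,(1+t)x_2)$. This fixes $|e|$. The length of a billiard path is critical with respect to its reflection points, so
$$\frac d{dt}\Big|_{t=0}|\sigma|=\int_\sigma\Big(\frac{dx_2}{ds}\Big)^2ds.$$
This is positive unless $\sigma$ is everywhere horizontal. By our exclusions, that forces $\sigma=e$.

So each nontrivial relation $\sum c_i|\sigma_i|-|e|=0$ has nonzero differential and defines an analytic hypersurface. There are countably many such relations. ∎

Now let $P$ satisfy (G1) and (G2), and let $Q$ be any polygon isospectral to $P$. All vertices of $P$ are diffractive. So for $P$ we have $Y=X$ and $G=\{1,\iota\}$, and saddle connections project to generalized diagonals. Fix a side $e$ of $P$, of length $r$, with angles $\alpha$ and $\alpha'$ at its ends.

### Step 1. The chains of length $2r$ in $Q$

By (G1), every chain of $P$ with length in $\mathbb Qr$ consists of copies of $e$ and $\bar e$. So $P$ has no such chain shorter than $2r$. Its chains of length $2r$ are $(e,\bar e)$ and $(\bar e,e)$. Lemma 2 gives
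$$m(I_{2r})=r/\pi,\qquad m(I_{2r'})=0\quad\text{for }r'\in\mathbb Qr,\ 0<r'<r.\tag{12}$$

Let $\mathcal L$ be the set of positive rational combinations of saddle lengths of $P$. Theorem C gives $\mathcal A\subset\mathcal L$. By Corollary 4(2) and induction, every saddle length of $Q$ lies in $\mathcal L$. Hence, by (G1), if a chain of $Q$ has length in $\mathbb Qr$, so does each of its segments.

Since $m(I_{2r})\neq0$, the polygon $Q$ has a chain of length $2r$. So $Q$ has a least saddle length $r'$ in $\mathbb Qr$. Proposition 3 applies to $Q$ at $r'$ and at all smaller elements of $\mathbb Qr$. Comparison with (12) gives $r'=r$.

Thus every chain of $Q$ of length $2r$ has either one segment or two segments of length $r$. Moreover, Proposition 3 and (12) give $n(r)\le|G|=2|G^+|$ for $Q$. The group $G^+$ acts freely on saddle connections. Therefore:

**(∗)** *The saddle connections of $Q$ of length $r$ form at most two $G^+$-orbits.*

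### Step 2. Reading off the angles

Put $L=2r$. We study the poles of the Mellin transform $\int_0^\infty\kappa^{z-1}I_L(\kappa)\,d\kappa$, continued from large $\operatorname{Re}z$. Write
$$M[f](z)=\int f(s)\cosh(s/2)^{-z}ds,$$
integrating along a horizontal line close to $\mathbb R$.

Suppose $f$ has convergent expansions $\sum_Ec_E^\pm e^{\mp Es}$ as $\operatorname{Re}s\to\pm\infty$. Integrating term by term shows that $M[f]$ is meromorphic, with poles only at the points $-2E-2l$, $l=0,1,2,\dots$. Its polar parts depend only on these expansions. If $E$ is not congruent modulo $\mathbb Z$ to another exponent, and $c_E^++c_E^-\ne0$, then $-2E$ is a pole.

The function $M[1]=2\sqrt\pi\,\Gamma(z/2)/\Gamma((z+1)/2)$ has zeros and poles only at integers.

For two segments of length $r$,
$$r\cosh u_1+r\cosh u_2=L\cosh\tfrac{u_2-u_1}2\cosh\tfrac{u_1+u_2}2.$$
So, up to a constant and the factor $\Gamma(z)L^{-z}$, the Mellin transform of $I_\gamma$ is as follows.

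| | $o=1$ | $o=-1$ |
|---|---|---|
| one segment | $M[1]$ | $M[d_1(is)]$ |
| two segments | $M[1]\cdot M[d_1(-is)d_2(is)]$ | $M[d_1(-is)]\cdot M[d_2(is)]$ |

The last three terms of (3) give poles only at integers.

Let $\mathcal N$ be the union of the sets $\mathbb Q+\mathbb Q\pi/\vartheta$, where $\vartheta$ runs over the finitely many angles of $P$ and $Q$. By (1), only two-segment chains with $o=1$ can produce poles outside $\mathcal N$.

**The polygon $P$.** Put $\mu=\pi/\alpha$ and $\mu'=\pi/\alpha'$. The relevant function is
$$d_{2\alpha}(is)\,d_{2\alpha'}(is)=\frac1{\alpha\alpha'}\sum_{j,l\ge1}\sin(j\pi\mu)\sin(l\pi\mu')\,e^{-(j\mu+l\mu')|s|}.\tag{13}$$
By (G2), all coefficients are nonzero and the exponents are distinct modulo $\mathbb Z$. Take the rightmost pole in each class modulo $2\mathbb Z$ outside $\mathcal N$, and divide by $-2$. This recovers the set
$$\mathcal E=\{j\mu+l\mu':j,l\ge1\}\setminus\mathcal N.$$

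The set $\mathcal N$ meets the rational plane $\mathbb Q\mu+\mathbb Q\mu'$ in finitely many lines through $0$. So $\mathcal E$ generates the lattice $\mathbb Z\mu+\mathbb Z\mu'$. In lattice coordinates, the closed cone spanned by $\mathcal E$ is the positive quadrant. Hence $\mathcal E$ determines $\{\mu,\mu'\}$ as the primitive lattice vectors on the boundary of that cone.

**The polygon $Q$.** Suppose that every saddle connection of length $r$ had both ends over a single vertex of $Q$. Then there would be no poles outside $\mathcal N$, contradicting $\mathcal E\neq\emptyset$.

So one of them projects to a path $\sigma$ in the double of $Q$ that joins distinct vertices $v,v'$. Call their angles $\vartheta,\vartheta'$. By (∗), the saddle connections of length $r$ are exactly the lifts of $\sigma$ and $\bar\sigma$.

Fix $\sigma_1$ and sum over $\sigma_2$ and $g\in G^+$. Each of $\theta_1,\theta_2$ then runs through the multiples of the corresponding cone angle of the double. The cotangent multiplication formula gives
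$$\sum_{l=0}^{q-1}d_{qA}(\theta+lA)=d_A(\theta).$$
So the sum of the functions $d_1(-is)d_2(is)$ is a positive multiple of $d_{2\vartheta}(is)d_{2\vartheta'}(is)$.

The numbers $1,\pi/\vartheta,\pi/\vartheta'$ must be rationally independent, since otherwise all poles would lie in $\mathcal N$. The argument used for (13) therefore applies to $Q$ as well. We conclude that $\{\vartheta,\vartheta'\}=\{\alpha,\alpha'\}$.

### Step 3. Assembling the boundary

The reflection $\iota$ fixes $v$ and $v'$. By (∗) it maps $\sigma$ to itself, so it fixes $\sigma$ pointwise. Thus $\sigma$ runs along $\partial Q$. It cannot reverse direction at a corner of angle $\pi/q$, because it would then return to $v$. So $\sigma$ is a boundary arc between consecutive diffractive vertices.

For each side of $P$ we have now found such an arc in $\partial Q$, with the same length and the same end angles. The side lengths of $P$ are distinct by (G1), so these $n$ arcs have disjoint interiors. By (H) their total length is $|\partial P|=|\partial Q|$, so they cover $\partial Q$.

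The $\alpha_i$ are distinct by (G2). So exactly two arc ends carry the angle $\alpha_i$, and they must meet at one vertex. Hence $\partial Q$ is a single closed curve, on which the arcs occur in the same cyclic order as the sides of $P$.

The exterior angles $\pi-\alpha_i$ already sum to $2\pi$. Any further corner would have angle $\pi/q$ with $q\ge2$ and would increase this sum. So there are no further corners. The polygons $P$ and $Q$ have the same sides and angles in the same cyclic order, and they are congruent. Together with Lemma 5, this proves Theorem A. ∎

Whether *every* convex polygon is determined by its spectrum is not decided by these arguments.
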